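# The stochastic Allen–Cahn equation converges to the continuum noisy voter model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fontes, Isopi, Newman and Ravishankar built the continuum noisy voter model from the marked Brownian web. They predicted that it describes the diffusion, annihilation and nucleation of kinks in the one-dimensional stochastic Ginzburg–Landau (Allen–Cahn) equation at low temperature. We prove this on the whole line, in equilibrium and from initial data with macroscopic domains. The length and time scales are exponentially large, and we identify them exactly.

## 1. Introduction

Consider

$$\partial_tu=\partial_x^2u-W'(u)+\sqrt{2\varepsilon}\,\xi,\qquad x\in\mathbb R,\tag{1.1}$$

where $\xi$ is space-time white noise. The potential $W$ is an even polynomial with $W(1)=W'(1)=0$, $W'<0$ on $(0,1)$ and $W''>0$ on $[1,\infty)$. The main example is $W(u)=\frac14(1-u^2)^2$, the dynamical $\Phi^4_1$ model.

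For small $\varepsilon$ the solution is close to $\pm1$ on long intervals separated by kinks. The kinks are expected to diffuse, annihilate and nucleate in pairs [HL, FV]. The introduction of [FINR] predicts that the scaling limit is the one constructed there from the marked Brownian web.

### Previous results

- **Polynomial scales.** Funaki [F] and Brassesco, De Masi and Presutti [BDP] derived the diffusion of one kink; see also [XZZ]. S. Weber [We] obtained annihilating Brownian motions from finitely many kinks. There is no nucleation on these scales.
- **Fixed intervals.** Eyring–Kramers laws are known [BG, BD]. The recent paper [BD] explicitly leaves aside the regime of diverging length.
- **The invariant measure on exponential scales.** Otto, H. Weber and Westdickenberg [OWW] estimated the probability of kinks. Bertini, Buttà and Di Gesù [BBD] proved that the kinks at one fixed time become a Poisson process. They describe this as a preliminary step towards the dynamics.

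To my knowledge, no dynamical scaling limit was known in the regime where nucleation occurs.

### The limit

From finitely many space-time points, run coalescing standard Brownian motions backwards in time. Mark the resulting forest at rate $1/2$, and give the marks independent uniform signs. Let $\Phi(t,x)$ be the sign of the first mark on the path from $(t,x)$. This defines the finite-dimensional laws of the stationary two-colour *continuum noisy voter model* of [FINR], with noise rate $1/2$.

Given $s_0:\mathbb R\to\{\pm1\}$, define $\Phi^{s_0}$ on $t>0$ in the same way, except that a path reaching $(0,y)$ unmarked receives the sign $s_0(y)$.

### Results

Let $E_0<E_1<\cdots$ be the eigenvalues of $\mathsf H=-\frac\varepsilon2\partial_a^2+\varepsilon^{-1}W(a)$ on $L^2(\mathbb R)$. Set

$$\sigma=\int_{-1}^1\sqrt{2W},\qquad m=E_1-E_0,\qquad \tau=\frac{\sigma}{2\varepsilon m^2},\qquad U_\varepsilon(t,x)=u(\tau t,x/m).$$

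**Theorem 1.** Let $u$ be the stationary solution of (1.1) whose fixed-time law is the Gibbs measure. As $\varepsilon\to0$, the space-time finite-dimensional distributions of $U_\varepsilon$ converge to those of $\Phi$.

**Theorem 2.** There is $\eta_0=\eta_0(W)>0$ with the following property. Let $s_0:\mathbb R\to\{\pm1\}$ have locally finitely many jumps. Let $u_0^\varepsilon$ be deterministic continuous initial data of subexponential growth. Suppose that on each compact set containing no jump,

$$s_0(x)\,u_0^\varepsilon(x/m)\ge1-\eta_0\quad\text{for all small }\varepsilon.$$

Then the finite-dimensional distributions of $U_\varepsilon$ on $t>0$ converge to those of $\Phi^{s_0}$.

**Corollary.** Fix $t>0$ and $x\in\mathbb R$.

1. In equilibrium, $\mathbb E[U_\varepsilon(0,x)U_\varepsilon(t,x)]\to\operatorname{erfc}(\sqrt{t/2})$.
2. If $u_0\equiv1$, then $\mathbb E\,U_\varepsilon(t,x)\to e^{-t/2}$.
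3. For solutions $u,v$ driven by the same noise, $\sup_{u_0,v_0}\mathbb E|u(\tau t,x)-v(\tau t,x)|\to2e^{-t/2}$.

For $W=\frac14(1-u^2)^2$, the classical tunnelling formula (see [BBD, Prop. 3.1]) gives $m^2\sim\frac{32\sqrt2}{\pi\varepsilon}e^{-2\sigma/\varepsilon}$. The magnetisation of the infinite system therefore relaxes at rate

$$\frac1{2\tau}\sim\frac{48}{\pi}\exp\Big(-\frac{4\sqrt2}{3\varepsilon}\Big).$$

Initial data without macroscopic domains, such as $u_0\equiv0$, are covered by part 3 of the Corollary but not by Theorem 2.

### Method

We never follow individual kinks in time. We construct a smooth local spin $S_z\approx\operatorname{sgn}u(z)$ and show that the rescaled generator acts on it as $\frac12(\partial_x^2-1)$. This follows from matching an upper bound on a Dirichlet form with an upper bound on the dual norm, in the spirit of the Dirichlet and Thomson principles.

Nucleation enters through an exact cancellation: $S_z''-m^2S_z$ has no component on the two lowest modes of $\mathsf H$. Because of it, a crude local Poincaré inequality controls all nucleation and annihilation events. The correlation functions then satisfy the dual equations of the voter model in the limit.

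## 2. Notation and standard facts

Constants $c,C>0$ do not depend on $\varepsilon$, which is always small. Put

$$R=\lceil\varepsilon^{-5/4}\rceil,\qquad H_J(w)=\int_J\tfrac12w'^2+W(w),\qquad d(a,b)=\Big|\int_a^b\sqrt{2W}\Big|.$$

Let $\|\cdot\|_J$ be the $L^2(J)$ norm, and let $\mathcal F_A$ be the $\sigma$-field generated by $u|_A$. A bounded measurable $G(u)$ is *smooth in $J$* if, for fixed $u|_{J^c}$, it is a $C^1$ function of $u|_J\in L^2(J)$ with uniformly bounded gradient $\nabla G$.

**(A) The transfer operator** ([S]; see also [BBD, §3]). Let $\psi_j$ be the normalised eigenfunctions of $\mathsf H$. They have parity $(-1)^j$, and we take $\psi_0,\psi_1>0$ on $(0,\infty)$. Put $\lambda_j=E_j-E_0$ and $K_r=e^{-r(\mathsf H-E_0)}$. Then

$$c\le E_0\le C,\quad\lambda_2\ge c,\quad\varepsilon\log m\to-\sigma,\quad\operatorname{Tr}K_1\le C,\quad K_r(a,a)\le C\varepsilon^{-1/2}\ \ (r\ge1).$$

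For $j=0,1$, the functions $\varepsilon^{1/4}\psi_j(1+\sqrt\varepsilon\,\cdot)$ converge locally uniformly to the same Gaussian. Note that $e^{-cR}$ is smaller than every power of $m$.

**(B) Gibbs measures.** The Gibbs measure $\mu$ is the law of the stationary Markov process in $x$ with two-point density $\psi_0(a)K_r(a,b)\psi_0(b)$. Its bridges $\mu_J^{a,b}$ are Brownian bridges of variance parameter $\varepsilon$, tilted by $e^{-\int_JW/\varepsilon}$. These measures have the two-sided strong Markov property [OWW, §3].

**(C) Dynamics** ([I, KR] on the line, [DP] on intervals). Equation (1.1) is well posed and order preserving. It is reversible for $\mu$, with Dirichlet form $\varepsilon\mu\|\nabla G\|^2$, and smooth cylinder functions form a core. The same holds on a bounded interval $J$ with boundary values $a,b$ and measure $\mu_J^{a,b}$.

**(D) A priori bound** (cf. [MW]). Let $Z$ solve $(\partial_t-\partial_x^2+1)Z=\sqrt{2\varepsilon}\xi$ with zero initial and boundary data. On the line, or on an interval of length at least 1 with boundary values bounded by $M$, every solution satisfies

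$$|u(t,x)|\le C\Big(1+M+t^{-1/2}+\sup_{[(t-1)_+,t]\times[x-1,x+1]}|Z|\Big).$$

Indeed, where $w=u-Z$ is large we have $(\partial_t-\partial_x^2)w\le-cw^3$. One compares $w$ with a constant plus $C[(t-t_0)^{-1/2}+(x-x_0)^{-1}+(x_1-x)^{-1}]$.

The supremum of $|Z|$ exceeds $y\ge1$ with probability at most $e^{-cy^2/\varepsilon}$. By invariance, the resulting tail bounds also hold under $\mu$ and its bridges.

**(E) Coupling by change of measure** (cf. [ATW]). On a bounded interval, the time-one laws of solutions started from $u_0$ and $v_0$ have relative entropy at most $C\|u_0-v_0\|_2^2/\varepsilon$. To see this, add the drift $(C+\frac1{1-t})(u-v)$ to the equation for $v$. Then $\|u(t)-v(t)\|_2\le(1-t)\|u_0-v_0\|_2$, and Girsanov's theorem applies.

**(F) Brascamp–Lieb inequality** [BL]. Let $\nu$ be the probability measure proportional to $e^{-V/\varepsilon}1_{\mathcal D}\,\mu_J^{a,b}$. Here $V\geq0$ is a continuous quadratic form, and $\mathcal D$ is convex and open in the uniform norm. If the Hessian of $H_J+V$ on $\mathcal D$ is at least $\kappa\|h\|_J^2$ for $h\in H_0^1(J)$, then

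$$\operatorname{Var}_\nu G\le\frac\varepsilon\kappa\,\nu\|\nabla G\|_J^2.$$

This follows from the finite-dimensional inequality by piecewise linear approximation.

## 3. Large deviations on long windows

**Lemma 3.** Fix $r,\eta,N>0$. Let $J$ have integer length at most $\varepsilon^{-N}$. Outside an event of $\mu$-probability at most $e^{-(r-o(1))/\varepsilon}$, there is $w$ with $\sup_J|u-w|\le\eta$ and $H_J(w)\le r$.

*Proof.* Fix $\beta>0$. Choose a $(1+\beta)$-Lipschitz map $\pi:\mathbb R\to\mathbb R$ that equals $\pm1$ near $\pm1$ and satisfies $|\pi(a)-a|\le\eta/2$ and $W\circ\pi\le W$. For $u\in C[0,1]$, let $\hat u$ be its linear interpolation with mesh $1/n$. Set

$$\Gamma(u)=\begin{cases}r,&\|u-\hat u\|_\infty\ge\eta/2,\\ \min\{r,H_{[0,1]}(\pi\circ\hat u)\},&\text{otherwise.}\end{cases}$$

This function is bounded and upper semicontinuous. It vanishes on an open neighbourhood $\mathcal U$ of the constants $\pm1$ that does not depend on $n$. Off $\mathcal U$ we have $H_{[0,1]}\ge c$.

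The set $\{H_{[0,1]}\le r\}$ is compact, so for large $n$ we have $\Gamma\le(1+\beta)^3H_{[0,1]}$. With $\theta=(1+\beta)^{-4}$, it follows that $\theta\Gamma-H_{[0,1]}\le-c$ off $\mathcal U$. Schilder's theorem and Varadhan's upper bound give

$$\sup_a\,E_a\Big[e^{(\theta\Gamma-\int_0^1W)/\varepsilon};\,\mathcal U^c\Big]\le e^{-c/\varepsilon},$$

where $E_a$ refers to $a+\sqrt\varepsilon B$. The bound is uniform for large $|a|$, because then either $\int W$ is large or the path moves by $|a|/2$.

The transfer kernel with the extra weight $e^{\theta\Gamma/\varepsilon}$ is symmetric. By Schur's test applied to the contribution of $\mathcal U^c$, its norm is at most $\|K_1\|+Ce^{-c/\varepsilon}$. Summing $\Gamma$ over the unit intervals of $J$,

$$\mu\big[e^{\theta\sum_i\Gamma_i/\varepsilon}\big]\le(1+Ce^{-c/\varepsilon})^{|J|}\le2.$$

If $\sum_i\Gamma_i<r$, take $w=\pi\circ\hat u$. Markov's inequality finishes the proof, since $\beta$ is arbitrary. ∎

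## 4. A local Poincaré inequality

Let $I=(-R,R)$, $I^*=(-2R,2R)$ and $\mathcal F=\mathcal F_{I^c}$.

**Proposition 4.** Fix $\theta,N>0$. For small $\varepsilon$ and all $G$ smooth in $I^*$,

$$\mu\big[(G-\mu[G|\mathcal F])^2\big]\le e^{\theta/\varepsilon}\mu\|\nabla G\|_{I^*}^2+e^{-N/\varepsilon}\|G\|_\infty^2.$$

The proof adapts the bisection method for spin systems [M]. We first estimate the kernel. Put $\delta_r=r^{-1/5}$.

**Lemma 5.** Fix $M\ge2$. For all $r\ge1$, the function $\log K_r$ is $C_M/\varepsilon$-Lipschitz on $[-M,M]^2$. If also $r\le4R$, $|a|\le M$, $s=\pm1$ and $|b-s|\le\delta_r$, then

$$|\varepsilon\log K_r(a,b)+d(a,s)|\le C_M\delta_r.\tag{4.1}$$

*Proof.* Shift the bridge by $t\zeta$, where $\zeta(x)=(1-x)_+$. The Cameron–Martin formula, Jensen's inequality and (D) give

$$\varepsilon\log\frac{K_r(a+t,b)}{K_r(a,b)}\ge-\mu^{a,b}_{[0,r]}\Big[t(a-u(1))+\frac{t^2}2+\int_0^1\big(W(u+t\zeta)-W(u)\big)\Big]\ge-C_M|t|.$$

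This proves the Lipschitz bound. It remains to prove (4.1) for $b=s=1$. Put $\alpha=\varepsilon^{1/4}$, so that $\alpha\le C\delta_r$.

*Upper bound.* We use Davies' exponential weights [Da]. Let $\rho'=(1-\alpha)\sqrt{2W}$ on $\{|y|\le M+1,\ ||y|-1|\ge\alpha\}$, and $\rho'=0$ elsewhere. Where $||y|-1|\ge\alpha/2$, we have

$$(W-\rho'^2/2)/\varepsilon\ge c\alpha^3/\varepsilon\ge E_0.$$

The IMS localisation formula at scale $\alpha$ therefore gives $\mathsf H-\rho'^2/(2\varepsilon)\ge E_0-C\varepsilon/\alpha^2$. Hence

$$\|e^{\pm\rho/\varepsilon}K_re^{\mp\rho/\varepsilon}\|\le e^{Cr\alpha^2}\le e^{C\alpha/\varepsilon}.$$

Test this against indicators of intervals of length $\varepsilon$ at $a$ and at $1$. The Lipschitz bound and $|\rho(a)-\rho(1)|\ge d(a,1)-C\alpha$ give the upper bound.

*Lower bound.* There is a path $w$ from $a$ to $1$ with $H_{[0,r]}(w)\le d(a,1)+C/r$. For large $r$, follow $|w'|=\sqrt{2W(w)}$, cross the $1/r$-neighbourhoods of the wells at unit speed, and then rest at 1.

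For $r\le2/\alpha$, shifting the Brownian bridge to $w$ and applying Jensen's inequality gives $\varepsilon\log K_r(a,1)\ge-H_{[0,r]}(w)-C\varepsilon r^2$. This suffices.

For larger $r$, the semigroup property and the Lipschitz bound give

$$K_r(a,1)\ge c\varepsilon\,K_{1/\alpha}(a,1)K_{r-1/\alpha}(1,1).$$

Since $\int W\psi_0^2\le C\varepsilon$, some $y$ with $|y-1|\le\alpha$ has $\psi_0(y)\ge1$. Then $K_t(y,y)\ge1$, so $K_t(1,1)\ge e^{-C\alpha/\varepsilon}$ for all $t\ge1$. ∎

*Proof of Proposition 4.* Call $\nu=\mu_{[0,r]}^{a,b}$ *admissible* if $a$ and $b$ are within $\delta_r$ of $\{\pm1\}$. We prove by induction on scales that admissible bridges with $r\le4R$ satisfy

$$\operatorname{Var}_\nu G\le A\,\nu\|\nabla G\|^2+B\|G\|_\infty^2.\tag{4.2}$$

**Choice of constants.** Put $p=e^{-(N+2\theta)/\varepsilon}$. By (D), fix $M$ so that $\nu(\sup|u|>M-1)\le p$ for all admissible $\nu$ with $1\le r\le4R$.

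Consider a subinterval of length $r/5$ at distance at least 1 from the ends. By the Feynman–Kac formula, (A) and (4.1),

$$\nu\big(||u|-1|>\delta_r\text{ throughout this subinterval}\big)\le\frac{C\varepsilon^{-1/2}e^{(E_0-c\delta_r^2/\varepsilon)r/5}}{K_r(a,b)}\le e^{(C-cr^{3/5})/\varepsilon}.\tag{4.3}$$

Take a constant $r_0$ so large that this is at most $p$ for $r\ge r_0$. Below, $C_M$ does not depend on $r_0$.

**Base case: $r_0/2\le r\le r_0$.** Let $s,s'\in\{\pm1\}$ be the wells near $a,b$. Put $W_*=2\max_{[-M,M]}W$ and $\widetilde W=W+(W/W_*)^n$, where $r_02^{-n}\le\delta_{r_0}$. This potential satisfies our standing assumptions. Let $\tilde\nu$ be its bridge from $s$ to $s'$.

The equation $w''=\widetilde W'(w)$ has exactly one solution with these boundary values. Indeed, $w'^2-2\widetilde W(w)=w'(0)^2$. So either $w\equiv s$, or $w$ is strictly monotone and the length $r$ determines $|w'(0)|$. The deterministic gradient flow therefore converges to this solution from any bounded initial condition.

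Fix $\eta>0$. By (D), comparison and continuity in the noise, there is $T$ such that the stochastic solution at time $T$ is within $L^2$ distance $\eta$ of $w$ with probability at least $1/2$. This is uniform in the initial condition and, by compactness, in $r$.

Two laws with relative entropy at most $h$ overlap by at least $e^{-h}/2$. By (E), any two transition laws at time $T+1$ thus overlap by at least $\frac18e^{-C\eta^2/\varepsilon}$. Since the dynamics is reversible and $\eta$ is arbitrary,

$$\operatorname{Var}_{\tilde\nu}G\le e^{o(1)/\varepsilon}\,\tilde\nu\|\nabla G\|^2.$$

Now choose $\zeta$ with boundary values $a-s$ and $b-s'$, supported within distance 1 of the ends, with $\|\zeta\|_{C^2}\le C\delta_r$. Let $\nu'$ be the law of $u-\zeta$ under $\nu$. Then $d\tilde\nu/d\nu'\propto e^{-\Delta/\varepsilon}$, where

$$\Delta(w)=\int_0^r\big(\widetilde W(w)-W(w+\zeta)+\zeta''w\big).$$

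Since $\widetilde W-W\ge(W/W_*-1)_+$, we have $\Delta\ge-C_M\delta_r$ everywhere. We also have $\Delta\le C_M\delta_r$ on $\{\sup|w|\le M\}$, an event of $\nu'$-probability at least $1-p$.

Thus $\tilde\nu\le e^{C_M\delta_r/\varepsilon}\nu'$ everywhere, and $\nu'\le e^{C_M\delta_r/\varepsilon}\tilde\nu$ on that event. This gives (4.2) with $A=e^{C_M\delta_{r_0}/\varepsilon}$ and $B=4p$.

**Induction step.** Let $r>r_0$, and suppose (4.2) holds for lengths in $[3r/5,4r/5]$. Given $u(2r/5)=x$, the density of $u(3r/5)$ is

$$\frac{K_{r/5}(x,y)K_{2r/5}(y,b)}{K_{3r/5}(x,b)}.$$

For $|x|\le M$, (4.1) shows that it dominates $\beta=e^{-C_M\delta_r/\varepsilon}$ times the uniform density on $[s'-\delta_r,s'+\delta_r]$.

Let $G_1=\nu[G|\mathcal F_{[0,2r/5]}]$ and $G_2=\nu[G|\mathcal F_{[3r/5,r]}]$. The minorisation and Jensen's inequality give a constant $g$ with $|g|\le\|G\|_\infty$ and

$$\beta\,\nu\big[(G_1-g)^2;\,|u(2r/5)|\le M\big]\le\nu[(G_1-G_2)^2].$$

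Therefore

$$\operatorname{Var}_\nu G\le5\beta^{-1}\sum_{i=1}^2\nu[(G-G_i)^2]+4p\|G\|_\infty^2.$$

Let $X$ be the first point of $[r/5,2r/5]$ where $||u|-1|\le\delta_r$, and put $X=2r/5$ if there is none. Then $\nu[(G-G_1)^2]\le\nu[\operatorname{Var}(G|\mathcal F_{[0,X]})]$. By (4.3), the conditional law on $[X,r]$ is an admissible bridge except with probability $p$. The term $G_2$ is symmetric. So (4.2) holds at length $r$ with constants $10\beta^{-1}A$ and $10\beta^{-1}(B+2p)$.

**Conclusion.** Iterate over the $O(\log\frac1\varepsilon)$ scales $(5/4)^jr_0$ up to $4R$. The product of the factors $10\beta^{-1}$ is at most $e^{C_M\delta_{r_0}/\varepsilon}$. For $r_0$ large we obtain (4.2) with $A\le e^{\theta/\varepsilon}$ and $B\le e^{\theta/\varepsilon}p$.

Under $\mu$, enlarge $I$ to the first point of $[-2R,-R]$ and the last point of $[R,2R]$ where $||u|-1|\le\delta_{4R}$. As in (4.3), these points exist except with probability $2p$. Enlarging the interval increases the mean conditional variance, and (4.2) applies on the enlarged interval. ∎

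## 5. A spin variable on which the generator closes

### 5.1 Construction

Fix a small $\gamma>0$. The constants $c,C$ may now depend on $\gamma$, but those implicit in $O(\gamma)$ and $O(\sqrt\gamma)$ do not.

Let $q$ be the kink, defined by $q'=\sqrt{2W(q)}$ and $q(0)=0$. Then $\|q'\|_2^2=\sigma$. The operator $-\partial_x^2+W''(q)$ has ground state $q'$, with isolated eigenvalue 0. Fix $\kappa>0$ smaller than its spectral gap. Adding $\kappa$ times the projection onto $q'$ gives an operator bounded below by $\kappa$.

Choose an even, nonnegative $k\in C_c^\infty(-\ell,\ell)$, with $\ell\ge1$ and $\|k\|_2=1$, close in $L^2$ to $q'/\sqrt\sigma$. Define

$$Y_z=\int k(x-z)u(x)\,dx,\qquad\mathcal C_z^\pm=\Big\{\sup_{|x-z|\le3R}|u(x)\mp q(x-z)|<\delta\Big\}.$$

Primes on $Y_z$ denote derivatives in $z$, and we omit the index when $z=0$. We choose $k$, then $\delta$, then $\eta<\frac12\int k$, all independent of $\varepsilon$, so that the following three properties hold.

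First, on $\mathcal C^\pm$ and for $h\in H_0^1(I)$,

$$\int_I\big(h'^2+W''(u)h^2\big)+\kappa\langle k,h\rangle^2\ge(1-\gamma)\kappa\|h\|_I^2.\tag{5.1}$$

Second, on $\mathcal C^\pm$ we have $\pm Y_R>\eta$, and

$$|\pm Y_z'/\sqrt\sigma-1|\le\gamma\quad\text{whenever }|z|\le2R\text{ and }|Y_z|\le\eta.\tag{5.2}$$

Third,

$$\mu(|Y|\le\eta)\le me^{o(1)/\varepsilon},\qquad\mu\big(|Y|\le\eta,\ u\notin\mathcal C^+\cup\mathcal C^-\big)\le me^{-c/\varepsilon}.\tag{5.3}$$

Property (5.1) holds by perturbation. Property (5.2) holds because $\pm Y_z$ is $C\delta$-close in $C^1$ to the odd, strictly increasing function $k*q$, whose slope at 0 is close to $\sqrt\sigma$.

To prove (5.3), consider functions $w_n$ on intervals increasing to $\mathbb R$, with energy at most $\sigma+o(1)$ and $Y(w_n)\to0$. Any local limit $w$ has $Y(w)=0$, so it vanishes at some point $z$. The inequality $H_{\mathbb R}(w)\ge\int\sqrt{2W(w)}|w'|$ then forces $|w|=|q(\cdot-z)|$, and $Y(w)=0$ forces $w=\pm q$. No energy is left at infinity, so the convergence is uniform on the whole intervals.

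Hence, for small $\eta$ and $c$, every $w$ with $H_{[-3R,3R]}(w)\le\sigma+c$ and $|Y(w)|\le2\eta$ is $\delta/2$-close to $\pm q$. Such a $w$ changes sign and comes within $o(1)$ of a well on each side, so its energy is at least $\sigma-o(1)$. Lemma 3 and (A) now give (5.3).

Let $0\le\chi\le1$ be smooth and even, equal to 1 on $[-\eta/2,\eta/2]$ and supported in $[-\eta,\eta]$. Define the odd function $\Theta$ and the *spin* $S_z$ by

$$\Theta'(y)=c_\varepsilon e^{-\kappa y^2/(2\varepsilon)}\chi(y),\qquad\Theta(\infty)=1,\qquad S_z=\Theta(Y_z).$$

Here $c_\varepsilon\le C\varepsilon^{-1/2}$. By Lemma 3, $S_z=\operatorname{sgn}u(z)$ with $\mu$-probability tending to 1, and $|u(z)|\to1$ in probability.

On $\mathcal C^\pm$, (5.2) shows that $S_z$ is monotone for $|z|\le2R$. Hence

$$\int_{-2R}^{2R}\Theta'(Y_z)\,dz\le\frac2{(1-\gamma)\sqrt\sigma}\quad\text{on }\mathcal C^\pm.\tag{5.4}$$

Put $\mathcal D_z=(\mathcal C_z^+\cup\mathcal C_z^-)\cap\{|Y_z|<\eta/2\}$. The functions $\Theta'$ and $\Theta''$ are polynomially bounded in $1/\varepsilon$, and exponentially small for $|y|\ge\eta/2$. By (D), all moments of $Y'$ and $Y''$ are bounded. So (5.3) and Hölder's inequality give

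$$\mu\big[(\Theta'(Y)+|S'|+|S''|)^j;\,\mathcal D^c\big]\le me^{-c/\varepsilon},\qquad j=1,2.\tag{5.5}$$

### 5.2 Static identities

**Lemma 6.** As $\varepsilon\to0$,

$$\mu|S'|\sim m,\qquad\mu[Y^2|S'|]\sim m\varepsilon/\kappa,\qquad\mu[S_0S_{x/m}]\to e^{-|x|}.\tag{5.6}$$

Moreover,

$$\mu\big|\mu[S''-m^2S\,|\,\mathcal F]\big|\le e^{-cR}.\tag{5.7}$$

*Proof.* For $r>2\ell$, the Markov property and reflection symmetry give

$$\mu[S_0S_r]=\sum_{j\text{ odd}}c_je^{-\lambda_j(r-2\ell)},\qquad c_j\ge0,\quad\sum_jc_j\le1.$$

Differentiating gives $\mu[S_0'S_R]=m\,\mu[S_0S_R]+O(e^{-cR})$. On $\mathcal D$ we have $S_0'S_R=|S_0'|$, so by (5.5),

$$\mu|S'|=m\,\mu[S_0S_R]+o(m).$$

In particular $\mu|S_R-S_0|\le2Rm\to0$. Hence $\mu[S_0S_R]\to1$ and $c_1\to1$. This proves the first and third claims of (5.6).

The same argument applies to the odd function with derivative $y^2\Theta'(y)/v$, where $v=\int_0^\infty y^2\Theta'(y)\,dy\sim\varepsilon/\kappa$. This proves the second claim.

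For (5.7), it suffices by the Markov property to test against $\Psi=\Psi(u(-R),u(R))$ with $|\Psi|\le1$. Expand the kernels

$$\Psi(a,b)\psi_0(a)\psi_0(b)\qquad\text{and}\qquad K_{2\ell}(a,b)\,\mu^{a,b}_{[-\ell,\ell]}[S_0]$$

in the basis $\psi_i\otimes\psi_j$, with coefficients $\Psi_{ij}$ and $T_{ij}$. By (A), both families are bounded in $\ell^2$. For $|z|<1$,

$$\mu[\Psi S_z]=\sum_{i,j}\Psi_{ij}T_{ij}\,e^{-\lambda_i(R+z-\ell)-\lambda_j(R-z-\ell)}.$$

Applying $\partial_z^2-m^2$ multiplies each term by $(\lambda_i-\lambda_j)^2-m^2$. This factor vanishes for $(i,j)=(0,1)$ and $(1,0)$. Also $T_{00}=T_{11}=0$, because $S$ is odd in $u$. Every remaining term has $\lambda_i+\lambda_j\ge\lambda_2\ge c$, which proves (5.7). ∎

### 5.3 Matching bounds

Let $f\in C_c^\infty(J_0)$ for an open interval $J_0$, and put $J=J_0/m$. Define

$$F_f=\int f(x)S_{x/m}\,dx,\qquad\mathsf A=\tfrac12(\partial_x^2-1),\qquad\mathcal E_J(G)=\frac\sigma{2m^2}\,\mu\|\nabla G\|_J^2.$$

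Thus $\mathcal E_{\mathbb R}$ is the Dirichlet form of the dynamics sped up by $\tau$.

**Proposition 7.** For small $\varepsilon$, uniformly over $G$ smooth in $J$,

$$\mathcal E_J(F_f)\le(1+O(\gamma))\|f\|_2^2,\tag{5.8}$$

$$|\mu[GF_{\mathsf Af}]|\le(1+O(\gamma))\|f\|_2\,\mathcal E_J(G)^{1/2}+o(1)\|G\|_\infty,\tag{5.9}$$

$$|\mathcal E_J(F_f,G)+\mu[GF_{\mathsf Af}]|\le O(\sqrt\gamma)\big(\|f\|_2^2+\mathcal E_J(G)\big)+o(1)(1+\|G\|_\infty).\tag{5.10}$$

*Proof of (5.8).* We have $\nabla F_f=m\int f(mz)\Theta'(Y_z)k(\cdot-z)\,dz$. Therefore

$$\|\nabla F_f\|^2\le m^2\int f(mz)^2\,\Theta'(Y_z)\int_{|z'-z|\le2\ell}\Theta'(Y_{z'})\,dz'\,dz.$$

On $\mathcal D_z$ use (5.2), (5.4) and (5.6). Off $\mathcal D_z$ use (5.5). The expectation is at most $(1+O(\gamma))\,2m^2\|f\|_2^2/\sigma$.

*Proof of (5.9).* Integration by parts gives

$$F_{\mathsf Af}=\frac1{2m}\int f(mz)\,(S_z''-m^2S_z)\,dz.\tag{5.11}$$

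Introduce the finite measure $\nu_z=\Theta'(Y_z)1_{\mathcal D_z}\,\mu$, and work first at $z=0$. On $\mathcal D$,

$$S''=\Theta'(Y)B,\qquad B=-\frac\kappa\varepsilon YY'^2+Y'',\qquad|B|\le C/\varepsilon.$$

Let $\bar B=\nu[B|\mathcal F]$, and decompose

$$S''-m^2S=\Theta'(Y)1_{\mathcal D}(B-\bar B)+Q,\qquad Q=S''1_{\mathcal D^c}-m^2S+\Theta'(Y)1_{\mathcal D}\bar B.$$

*The main term.* Under $\nu$, the field outside $I$ determines which of $\mathcal C^\pm$ occurs. So, given $\mathcal F$, the measure $\nu$ is a bridge tilted by $e^{-\kappa Y^2/(2\varepsilon)}$ and restricted to a convex set. By (5.1) and (F),

$$\nu\big[(G-\nu[G|\mathcal F])^2\big]\le\frac\varepsilon{(1-\gamma)\kappa}\,\nu\|\nabla G\|_I^2.$$

By (5.2) and (5.6), $\nu[B^2]\le(1+O(\gamma))\,\kappa\sigma^{3/2}m/\varepsilon$. The Cauchy–Schwarz inequality gives

$$|\nu[G(B-\bar B)]|\le(1+O(\gamma))\,\sigma^{3/4}m^{1/2}\big(\nu\|\nabla G\|_I^2\big)^{1/2}.\tag{5.12}$$

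*The remainder.* By (5.5) and (5.7),

$$\nu|\bar B|=\mu\big|\mu[S''1_{\mathcal D}|\mathcal F]\big|\le e^{-cR}+m^2+me^{-c/\varepsilon}.$$

Since $\Theta'$ and $\bar B$ are polynomially bounded, this and (5.5) give $\mu[Q^2]\le me^{-c/\varepsilon}$. Also $\mu[Q|\mathcal F]=\mu[S''-m^2S|\mathcal F]$, which is controlled by (5.7). Write

$$\mu[GQ]=\mu\big[(G-\mu[G|\mathcal F])Q\big]+\mu\big[G\,\mu[Q|\mathcal F]\big].$$

Proposition 4, with $\theta$ small and $N$ large, yields

$$|\mu[GQ]|\le m^{1/2}e^{-c/\varepsilon}\big(\mu\|\nabla G\|_{I^*}^2\big)^{1/2}+m^3\|G\|_\infty.\tag{5.13}$$

*Summation.* Translate (5.12) and (5.13) to each $z$ with $mz\in\operatorname{supp}f$. Integrating over these $z$, Fubini's theorem and (5.4) give

$$\int\nu_z\|\nabla G\|_{z+I}^2\,dz\le\frac{2\,\mu\|\nabla G\|_J^2}{(1-\gamma)\sqrt\sigma},\qquad\int\mu\|\nabla G\|_{z+I^*}^2\,dz\le4R\,\mu\|\nabla G\|_J^2.$$

Apply the Cauchy–Schwarz inequality in (5.11), using $\int f(mz)^2dz=\|f\|_2^2/m$. The main term contributes at most

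$$(1+O(\gamma))\,\|f\|_2\,\frac{\sqrt\sigma}{\sqrt2\,m}\big(\mu\|\nabla G\|_J^2\big)^{1/2}.$$

The remainder contributes at most $o(1)\|f\|_2\mathcal E_J(G)^{1/2}+m\|f\|_1\|G\|_\infty$. This proves (5.9).

*Proof of (5.10).* Since $e^{-|x-y|}$ is the Green function of $-\mathsf A$, (5.6) gives $-\mu[F_fF_{\mathsf Af}]\to\|f\|_2^2$. So $F_f$ almost attains equality in (5.9).

Apply (5.9) to $F_f+sG$ with $|s|\le1$, and use $ab\le(a^2+b^2)/2$ and (5.8). This gives

$$-s\big(\mu[GF_{\mathsf Af}]+\mathcal E_J(F_f,G)\big)\le O(\gamma)\|f\|_2^2+\tfrac12s^2\mathcal E_J(G)+o(1)(1+\|G\|_\infty).$$

Take $s=\pm\sqrt\gamma$. ∎

## 6. Duality and the proof of Theorem 1

Theorem 2 will require boundary conditions, so we treat two settings together.

- The line: $L=\infty$, $\Lambda=\mathbb R$ and $\mu'=\mu$.
- An interval: $\Lambda=(-L/m,L/m)$ with both boundary values equal to a fixed $M\ge2$, and $\mu'=\mu_\Lambda^{M,M}$.

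Let $P_t$ be the semigroup of the dynamics on $\Lambda$ sped up by $\tau$, and let $\mathcal E'$ be its Dirichlet form.

**Lemma 8.** Let $J=J_0/m$ for an interval $J_0\Subset(-L,L)$. On $\mathcal F_J$, the measure $\mu'$ has a density $\varrho$ with respect to $\mu$ that depends only on $u|_{\partial J}$. There is $\varrho_0$ with $c\le\varrho_0\le4$ and $\mu|\varrho-\varrho_0|\le e^{-c/m}$.

*Proof.* Assume $L<\infty$. We first show that $\phi=\psi_1/\psi_0$ satisfies $\|\phi\|_\infty\to1$. The Wronskian identity

$$\psi_0(a)^2\phi'(a)=\frac{2m}\varepsilon\int_a^\infty\psi_0\psi_1$$

shows that the odd function $\phi$ is increasing. Let $a_0>1$ solve $W(a_0)=2\varepsilon E_1$. By (A), $\phi(a_0)\to1$.

For $y\ge a\ge a_0$ and $j=0,1$, we have $\psi_j''(y)\ge\varepsilon^{-2}W(a)\psi_j(y)$. Hence $\psi_j(y)\le\psi_j(a)e^{-(y-a)\sqrt{W(a)}/\varepsilon}$. The Wronskian identity then gives $\phi'/\phi\le m/\sqrt W$ on $[a_0,\infty)$, and the integral of this bound tends to 0.

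Put $p_t(a,b)=K_t(a,b)/(\psi_0(a)\psi_0(b))$. Then

$$\varrho(a,b)=p_t(M,a)\,p_{t'}(M,b)/p_{2L/m}(M,M)$$

for some $t,t'\ge c/m$. The Lipschitz bound of Lemma 5, with $r\to\infty$, gives $\psi_0(M)\ge e^{-C/\varepsilon}$. By the spectral expansion,

$$p_t(M,\cdot)=1+e^{-mt}\phi(M)\phi(\cdot)+O(e^{-c/m})\quad\text{in }L^2(\psi_0^2\,da),$$

and $1\le p_{2L/m}(M,M)\le3$. Define $\varrho_0$ by dropping the two remainders in the numerator. ∎

In particular $\mu'(\varrho>5)\le5e^{-c/m}$. For $G$ smooth in $\Lambda$, apply (5.10) to $\varrho1_{\{\varrho\le5\}}\mu'[G|\mathcal F_J]$. The event $\{\varrho>5\}$ is negligible because $\|\nabla F_f\|\le C\varepsilon^{-1/2}$. For $f\in C_c^\infty(-L,L)$ we obtain $\mathcal E'(F_f)\le5\mathcal E_J(F_f)+o(1)$ and

$$|\mathcal E'(F_f,G)+\mu'[GF_{\mathsf Af}]|\le O(\sqrt\gamma)\big(\|f\|_2^2+\mathcal E'(G)\big)+o(1)(1+\|G\|_\infty).\tag{6.1}$$

By (C) and truncation, (6.1) holds for all bounded $G$ in the form domain.

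**The dual process.** Take points $z_i=(t_i,x_i)$ with $t_i>0$. Run standard Brownian motions backwards from them, annihilating in pairs when they meet. Write $\mathbf P$ and $\mathbf E$ for their law and expectation. Let $\mathbf X$ be the set of survivors at time 0, and let

$$\omega=\exp\big(-\tfrac12\cdot\text{total lifetime of all particles down to time }0\big).$$

The annihilating paths are the branches of the coalescing forest that carry an odd number of starting points. Averaging over the signs of the marks gives zero unless these branches are unmarked. Hence

$$\mathbb E\prod_i\Phi^{s_0}(z_i)=\mathbf E\Big[\omega\prod_{y\in\mathbf X}s_0(y)\Big].\tag{6.2}$$

**Proposition 9.** Start the dynamics on $\Lambda$ from a law $G_\varepsilon\mu'$ with $\sup_\varepsilon\|G_\varepsilon\|_\infty<\infty$. Let $|x_i|<L$, and put $c_\varepsilon(\mathbf y)=\mathbb E\prod_{y\in\mathbf y}\operatorname{sgn}U_\varepsilon(0,y)$. Let $\mathcal X$ be the event that a dual particle leaves $(-L,L)$. Then $|U_\varepsilon(z_i)|\to1$ in probability, and

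$$\limsup_{\varepsilon\to0}\Big|\mathbb E\prod_i\operatorname{sgn}U_\varepsilon(z_i)-\mathbf E[\omega\,c_\varepsilon(\mathbf X);\mathcal X^c]\Big|\le\mathbf P(\mathcal X).$$

This remains true if the times in $U_\varepsilon(z_i)$ are shifted by a common $o(1)$.

*Proof.* The density with respect to $\mu'$ stays bounded in time. By Lemma 8, the first claim holds and we may replace signs by spins. In particular, the limits below do not depend on $\gamma$.

For any uniformly bounded sequence of functions $G$, define

$$C_n^\varepsilon(t,\mathbf x)=\mu'\Big[P_tG\prod_{i=1}^nS_{x_i/m}\Big],\qquad\mathbf x\in(-L,L)^n.$$

*Compactness.* By (5.6) and Lemma 8, $\mu'|S_{x/m}-S_{y/m}|\le6|x-y|+o(1)$ locally uniformly. For $\Pi=\prod_iF_{f_i}$, the spectral theorem gives

$$\Big|\frac d{dt}\mu'[\Pi\,P_tG]\Big|\le\mathcal E'(\Pi)^{1/2}\mathcal E'(P_tG)^{1/2}\le Ct^{-1/2}.$$

So the $C_n^\varepsilon$ are asymptotically equicontinuous on compact subsets of $[0,\infty)\times(-L,L)^n$. Along a subsequence, they all converge locally uniformly to continuous functions $C_n$. Since $S^2\to1$ in probability, $C_n$ reduces to $C_{n-2}$ when two coordinates coincide.

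*The equation.* Let the $f_i$ have disjoint supports, and put $\Pi_i=\prod_{j\ne i}F_{f_j}$. For small $\varepsilon$ the gradients $\nabla F_{f_i}$ have disjoint supports, so

$$\frac d{dt}\mu'[\Pi\,P_tG]=-\mathcal E'(\Pi,P_tG)=-\sum_i\mathcal E'(F_{f_i},\Pi_iP_tG).$$

Here $\mathcal E'(\Pi_iP_tG)\le C(1+1/t)$, with $C$ independent of $\gamma$. Apply (6.1) and integrate over a compact interval of positive times. Let $\varepsilon\to0$ and then $\gamma\to0$. Off the diagonals we get

$$\partial_tC_n=\tfrac12(\Delta-n)C_n$$

in the sense of distributions, and hence classically.

Evaluate these functions along the backward annihilating particles, and multiply by the part of the weight $\omega$ accumulated so far. The resulting process is continuous at collisions. By Itô's formula it is a bounded martingale until a particle leaves $(-L,L)$.

*Several times.* Let $t^1<\dots<t^p$ be the distinct times, let $\mathbf x^j$ be the set of positions at time $t^j$, and put $t^0=0$. Apply the above to

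$$G^0=G_\varepsilon,\qquad G^j=\Big(\prod_{x\in\mathbf x^j}S_{x/m}\Big)P_{t^j-t^{j-1}}G^{j-1}.$$

The limits $C^j$ are bounded by 1, because $\mu'|G^j|\le1$. They satisfy $C^j(0,\mathbf y)=C^{j-1}(t^j-t^{j-1},\mathbf y\cup\mathbf x^j)$. The martingales therefore join into one martingale bounded by 1. Stopping it when $\mathcal X$ occurs proves the inequality along the subsequence.

Every sequence has such a subsequence, so the claim follows. A common shift of the times changes only $t^1-t^0$, and is covered by local uniform convergence. ∎

**Proof of Theorem 1.** Take $L=\infty$ and $G_\varepsilon=1$. By stationarity we may assume all $t_i\ge T$. On $\{\mathbf X\ne\emptyset\}$ we have $\omega\le e^{-T/2}$. So every limit point of $\mathbb E\prod_i\operatorname{sgn}U_\varepsilon(z_i)$ is within $e^{-T/2}$ of $\mathbf E[\omega;\mathbf X=\emptyset]$.

By the argument for (6.2), the same is true of $\mathbb E\prod_i\Phi(z_i)$. Let $T\to\infty$. These correlations determine the joint law of the signs, and $|U_\varepsilon(z_i)|\to1$ in probability. ∎

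## 7. Deterministic initial data

### 7.1 A solution in the plus phase is almost maximal

Fix one value of $\gamma$ from now on. In this subsection time is not rescaled.

**Lemma 10.** There is $\eta_0=\eta_0(W)>0$ such that the following holds for small $\varepsilon$. Let $u,v$ solve (1.1) on the line with the same noise, with initial data independent of the noise. Put $J=[-R^2,R^2]$ and

$$\mathcal B=\{u(R,x)>v(R,x)+m^2\text{ for some }|x|\le1\}.$$

(a) If $v_0\ge1-\eta_0$ on $J$, then $\mathbb P(\mathcal B)\le m^{4/3}$.

(b) If $v_0$ has law $\mu$, then $\mathbb P\big(\mathcal B,\ Y_z(v_0)>0\text{ for all }z\in J\big)\le m^{4/3}$.

*Proof.* By (D), except with probability $m^2$, we have $|u|,|v|\le C(1+t^{-1/2})$ on $[0,R]\times J$. We use the maximum principle twice on subintervals of $J$. By the Feynman–Kac formula, the lateral boundary contributes at most $e^{CR-cR^3}\le e^{-R}$ at distance $R^2/8$ or more from it.

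**Step 1: the noise is a small error plus a forcing of bounded cost.** For $h\in L^2([0,R]\times\mathbb R)$, let $Z^h$ solve $(\partial_t-\partial_x^2+1)Z^h=h$ with zero initial data. Let $r_1$ be the infimum of $\frac14\|h\|_2^2$ over all $h$ with $|Z-Z^h|\le\eta_0$ on $[0,R]\times J$. The choice $h=0$ works with probability at least $1/2$. Borell's inequality [Bo] therefore gives $\mathbb P(r_1>r)\le e^{-r/\varepsilon}$.

In case (b), let $r_2$ be the infimum of $H_J(w)$ over all $w$ with $\sup_J|w-v_0|\le\eta_0$. By Lemma 3 and independence, $r_1+r_2<1.5\sigma$ except with probability $m^{3/2-o(1)}$.

A function $w$ of bounded energy is within $o(1)$ of a well on some interval of length $2\ell$ in each component of $J\setminus\frac12J$. The condition $Y_z(v_0)>0$ forces that well to be $+1$. Cut $w$ at these two places, join it to the constant 1, and take the minimum with 1.

We obtain $w_0\le1$, equal to 1 outside a bounded set, and an admissible $h$, such that

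$$v_0\ge w_0-\eta_0\ \text{ on }\tfrac12J,\qquad H_{\mathbb R}(w_0)+\tfrac14\|h\|_2^2\le1.6\sigma.$$

In case (a) the same holds with $w_0\equiv1$.

**Step 2: a lower barrier.** Let $V'=W'+C_0\eta_0$, where $C_0=1+\max_{[-2,2]}|W''|$. Then $V$ has a local minimum at $a_*=1-\theta$, with $\eta_0\le\theta\le C\eta_0$. Normalise $V(a_*)=0$. On the line, solve

$$\partial_tw=\partial_x^2w-V'(w)-|h|,\qquad w(0)=w_0-\theta.$$

By comparison, $w\le a_*$. Put $g=-\partial_x^2w+V'(w)$ and $\mathcal V(t)=\int\frac12(\partial_xw)^2+V(w)$. Then

$$\mathcal V'(t)=-\|g\|_2^2-\langle g,|h|\rangle\le\tfrac14\|h(t)\|_2^2.\tag{7.1}$$

Define $b\in(-1,0)$ by $2d(b,1)=1.9\sigma$. The energy bound gives $w_0\ge b+c$. For small $\eta_0$ we have $V>0$ on $[b,a_*)$ and $\mathcal V(0)\le(1+C\eta_0)H_{\mathbb R}(w_0)$.

So (7.1) gives $\mathcal V\le1.7\sigma$ until $w$ first touches $b$. Touching $b$ would require $\mathcal V\ge2\int_b^{a_*}\sqrt{2V}\ge1.8\sigma$. Hence $w>b$ at all times, and the identity in (7.1) yields $\int_0^R\|g\|_2^2\,dt\le C$.

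At a spatial minimum $x_*$ of $w$,

$$V(w(x_*))=\int_{-\infty}^{x_*}g\,\partial_xw\le C\|g\|_2.$$

Thus $\min_xw\ge a_*-\eta_0$ outside a set $\mathcal T$ of times whose measure is bounded independently of $\varepsilon$.

By the choice of $C_0$, the function $D=(w+Z-Z^h-v)_+$ satisfies $\partial_tD\le\partial_x^2D+CD$ on $\frac12J$. It vanishes there at time 0. Hence $v\ge w-2\eta_0$ on $[0,R]\times\frac14J$.

**Step 3: contraction.** For small $\eta_0$ we have $W''\ge c$ on $[a_*-3\eta_0,\infty)$. On $\frac14J$, the function $D=(u-v)_+$ therefore satisfies

$$\partial_tD\le\partial_x^2D+(C1_{\mathcal T}(t)-c)D.$$

Starting from time 1, this gives $D(R,x)\le Ce^{-cR}\le m^2$ for $|x|\le1$. ∎

### 7.2 Proof of Theorem 2

Fix points $z_i=(t_i,x_i)$ with $t_i>0$, and a bounded continuous increasing function $\Psi$. We prove

$$\limsup_{\varepsilon\to0}\mathbb E\,\Psi\big((U_\varepsilon(z_i))_i\big)\le\mathbb E\,\Psi\big((\Phi^{s_0}(z_i))_i\big).\tag{7.2}$$

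The symmetry $u\mapsto-u$ then gives the matching lower bound. Such functions $\Psi$ determine convergence in law, so this proves the theorem.

Fix $L$ large and $\beta$ small. Define

$$A^-_\beta=\{x:\ |x|\le L-2-\beta,\ s_0=-1\text{ on }(x-\beta,x+\beta)\},\qquad A^+=\overline{[-L-1,L+1]\setminus A^-_{2\beta}}.$$

Let $v$ be a stationary solution driven by the same noise as $u$. Let $\mathcal G$ be the event that $S_{x/m}(v_0)$ is positive for all $x\in A^+$ and negative for all $x\in A^-_{3\beta}$.

**Step 1: $\liminf\mathbb P(\mathcal G)>0$.** The function $\Phi(0,\cdot)$ is a two-state Markov chain with jump rate $1/2$ [FINR]. So it has the prescribed signs on $A^+\cup A^-_{3\beta}$ with some probability $p_0>0$.

Take a grid of mesh at most $h$ that contains the endpoints of these sets. By Theorem 1, the spin takes the prescribed values $\pm1$ at the grid points with probability at least $p_0-o(1)$.

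If it does so and $\mathcal G$ fails, then on some cell the total variation of $S$ exceeds the absolute value of its increment by at least 2. By (5.6), the expected excess on a cell of length $h'$ tends to $h'-(1-e^{-h'})\le h'^2$. Letting $h\to0$ gives $\liminf\mathbb P(\mathcal G)\ge p_0$.

**Step 2: domination at time $R$.** Each point of $[-L,L]$ has its $\beta/2$-neighbourhood inside $A^+$ or inside $A^-_\beta$. In the first case apply Lemma 10(b) to $(u,v)$. In the second apply Lemma 10(a) to $(-v,-u)$. A union bound over $O(1/m)$ unit intervals shows that on $\mathcal G$, except with probability $o(1)$,

$$u(R)\le v(R)+m^2\quad\text{on }\Lambda=(-L/m,L/m).$$

By reversibility and (5.3),

$$\mathbb E\big[(S_z(v(R))-S_z(v_0))^2\big]\le2R\varepsilon\,\mu[\Theta'(Y)^2]\to0.$$

So at any given point, $v(R)$ has the sign of $v_0$ with probability tending to 1.

**Step 3: boundary conditions.** By (D) and $\tau\le e^{C/\varepsilon}$, we can fix $M$ so that, with probability tending to 1, $u,v<M$ on $\partial\Lambda$ at all times in $[R,\tau\max_it_i]$.

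Let $\tilde v$ have law $\mu'=\mu_\Lambda^{M,M}$, independently of everything else. Define $v'$ as follows. If $\tilde v$ meets $v(R)$ in both end intervals $\pm[L-1,L]/m$, replace $\tilde v$ by $v(R)$ between their first and last meeting points. Otherwise keep $\tilde v$. By the two-sided strong Markov property, $v'$ has law $\mu'$.

Now condition on

$$\mathcal G'=\mathcal G\cap\{\tilde v<0\text{ at both points }\pm(L-1)/m\}.$$

By Step 1, Lemma 8 and Theorem 1, the probability of $\mathcal G'$ is bounded below. This event is independent of the noise, so the law of $u$ is unchanged. The conditional law of $v'$ has bounded density with respect to $\mu'$, and $v'$ is independent of the noise after time $R$.

Since $\pm(L-1)\in A^+$, both meetings occur with conditional probability tending to 1. Thus, with conditional probability tending to 1,

$$v'\ge v(R)\ge u(R)-m^2\ \text{ on }\Lambda,\qquad v'=v(R)\ \text{ on }[-(L-1),L-1]/m.$$

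In particular, $\operatorname{sgn}v'(y/m)\to s_0(y)$ in probability whenever $|y|\le L-3$ and $y$ is at distance more than $3\beta$ from the jumps of $s_0$.

**Step 4: conclusion.** With probability tending to 1, $u$ lies below the solution on $\Lambda$ with boundary values $M$ started at time $R$ from $u(R)\vee v'$. This initial condition is within squared $L^2$ distance $2Lm^3$ of $v'$. By (E) and Pinsker's inequality, replacing it by $v'$ changes the law after time $R+1$ by $o(1)$ in total variation.

Apply Proposition 9 to the solution started from $v'$, noting that $R/\tau\to0$. Its limiting correlations differ from (6.2) by at most twice the probability that some dual particle leaves $[-(L-3),L-3]$ or ends within $3\beta$ of a jump of $s_0$. This probability tends to 0 as $\beta\to0$ and then $L\to\infty$. This proves (7.2). ∎

**Proof of the Corollary.** The bound (D) gives uniform integrability. Part 1 follows from Theorem 1 and the two-point function in [FINR, Theorem 1.1(5)]. Part 2 follows from Theorem 2 and (6.2).

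For part 3, place $u$ and $v$ between the solutions started from $\pm\max\{|u_0|,|v_0|,1\}$. Theorem 2 applies to these for every $\varepsilon$-dependent choice of $u_0,v_0$, which gives the upper bound. The choice $u_0\equiv1$, $v_0\equiv-1$ attains it. ∎
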